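\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\newcommand{\bp}{\par\noindent{\bf Proof }\,}
\newcommand{\ep}{{\bf Q.E.D.}\par\medskip}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\mC}{{\mathbb C}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\loc}{\mathop{\rm loc}\nolimits}
\newcommand{\Gal}{\mathop{\rm Gal}\nolimits}
\newcommand{\Lie}{\mathop{\rm Lie}\nolimits}
\newcommand{\End}{\mathop{\rm End}\nolimits}

\title{\bf On the Modularity of Small Points and the\\ Dynamical Manin-Mumford Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hrushovski deduced the Manin-Mumford conjecture from the modularity of certain groups defined by difference equations. We show that points of small height are modular on all projective varieties over $\Qb$, with no group and no difference equation: a subvariety of a product of two varieties in which small points are dense is, up to finite covers, a fibre product. We deduce that every minimal relation among three or more small points comes from the addition law of a semi-abelian variety. This proves the dynamical Manin-Mumford and Bogomolov conjectures for such relations, for arbitrary polarized endomorphisms in arbitrary dimension.

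\medskip
\noindent{\bf 2020 Mathematics Subject Classification:} 37P55, 11G50, 14G40.

\noindent{\bf Keywords and Phrases:} Preperiodic points, Small points, Modularity, Dynamical Manin-Mumford conjecture.
\end{abstract}

\section{Introduction}

A \emph{polarized dynamical system} is a projective variety $X$ over $\Qb$ with a morphism $f:X\to X$ such that $f^*L\cong L^{\otimes q}$ for some ample $L$ and some $q\ge2$. An \emph{affine quotient} of it is a dominant rational map $\pi:X\dashrightarrow G/\Gamma$ with $\pi\circ f=\bar\alpha\circ\pi$. Here $G$ is a semi-abelian variety, $\Gamma$ is a finite group of automorphisms of the variety $G$, and $\bar\alpha$ is induced by an isogeny $\alpha:G\to G$. We prove the following case of the dynamical Manin-Mumford and Bogomolov conjectures.

\begin{theor}\label{DMM}
Let $(X_1,f_1),\dots,(X_n,f_n)$ be polarized dynamical systems, with $n\ge3$. Let $Z\subset X_1\times\dots\times X_n$ be an irreducible subvariety which maps onto every product of $n-1$ of the factors. The following are equivalent.
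\begin{itemize}
\item[\rm(a)] The preperiodic points of $f_1\times\dots\times f_n$ are Zariski dense in $Z$.
\item[\rm(b)] For every $\varepsilon>0$, the points of canonical height less than $\varepsilon$ are Zariski dense in $Z$.
\item[\rm(c)] There are affine quotients $\pi_i:X_i\dashrightarrow G_i/\Gamma_i$ and a torsion coset $V\subset\prod G_i$, with image $\bar V$ in $\prod G_i/\Gamma_i$, such that $Z$ is the closure of an irreducible component of $(\pi_1\times\dots\times\pi_n)^{-1}(\bar V)$.
\end{itemize}
\end{theor}

There is no condition on the maps, on the dimensions of the $X_i$, or on the codimension of $Z$. Call $(X,f)$ \emph{primitive} if no iterate of $f$ preserves a fibration, even a multivalued one. Precisely, no algebraically closed field strictly between $\Qb$ and the algebraic closure of $\Qb(X)$ should be preserved by an extension of a positive power of $f^*$.

\begin{cor}\label{Binary}
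Suppose that none of the $(X_i,f_i)$ has an affine quotient of positive dimension. Let $Z\subset\prod X_i$ be any irreducible subvariety satisfying {\rm(a)} or {\rm(b)}.
\begin{itemize}
\item[\rm(i)] If $Z$ maps onto $X_i\times X_j$ for all $i\ne j$, then $Z=\prod X_i$.
\item[\rm(ii)] If the systems are primitive and $Z$ maps onto each $X_i$, then $Z=\prod_IZ_I$ for a partition of the indices into sets $I$, where $Z_I\subset\prod_{i\in I}X_i$ is generically finite over each of its factors.
\end{itemize}
\end{cor}

The two conjectures go back to Zhang \cite{Zh95}; their first form had to be amended by Ghioca, Tucker and Zhang \cite{GTZ}. For abelian varieties they are theorems of Raynaud \cite{Ra} and of Ullmo and Zhang \cite{Ul,Zh98}. For products of projective lines they were proved by Ghioca, Nguyen and Ye \cite{GNY1,GNY2}, with complements by Mavraki, Schmidt and Wilms \cite{MSW} and a uniform version by Ji and Yap \cite{JY}. The article \cite{GNY2} is the closest to ours. It treats hypersurfaces in $({\mathbb P}^1)^n$ by equidistribution and the theory of Julia sets in one variable. In higher dimension there are results for lifts of Frobenius by Xie \cite{Xie} and for polynomial maps of the plane by Dujardin, Favre and Ruggiero \cite{DFR}; see \cite{GT} for a recent account. For \emph{invariant} subvarieties, a reduction to pairs of factors comes from the model theory of difference fields \cite{CH,MS}. We do not prove the conjectures in general: subvarieties of a single factor, and finite correspondences between two factors, are not classified here.
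\medskip

Our starting point was Hrushovski's proof of the Manin-Mumford conjecture \cite{Hr}, as explained by Pink and Roessler \cite{PR}. It places the torsion points in a group defined by a difference equation, and shows that this group is modular. No such equation is known for the preperiodic points of a general endomorphism. Nevertheless we show in Section~2 that modularity holds, and that it holds for the small points of any non-negative semipositive height (Theorem~\ref{Mod}). As in \cite{Ul,Zh98,GNY2}, we apply equidistribution to fibre products. The new observation is that the powers of a certain self-adjoint operator become constant for reasons of dimension, so that the operator is a projection.

In Section~3 we show, still for arbitrary heights, that relations among three or more points come from groups (Theorem~\ref{Group}). The passage from modularity to groups follows Hrushovski and Pillay \cite{HP,Pi}, and resembles its use in incidence geometry by Elekes and Szab\'o \cite{ES} and by Bays and Breuillard \cite{BB}. Dynamics enters only in Section~4.

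\section{Modularity of small points}

Put $k=\Qb\subset\mC$. Varieties are irreducible and defined over $k$ unless we say otherwise. By a \emph{height} on a projective variety we mean the function $h=h_{\bar L}$ attached to an ample line bundle with a semipositive adelic metric \cite{Zh95}, under the assumption that $h\ge0$. Such an $\bar L$ is nef. Canonical heights of polarized dynamical systems are examples. Heights pull back to heights under finite morphisms, and on a product we use the sum of the heights. A subvariety is \emph{small} if its points of height less than $\varepsilon$ are Zariski dense for every $\varepsilon>0$.

\begin{theor}\label{Mod}
Let $X$ and $Y$ be projective varieties with heights, and let $Z\subset X\times Y$ be a small subvariety which maps onto both factors. Let $K_X$ and $K_Y$ be the algebraic closures of $k(X)$ and $k(Y)$ in $k(Z)$. Then $K_X$ and $K_Y$ are algebraically independent over $K_X\cap K_Y$.
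\end{theor}

\noindent{\bf Remark} Thus $Z$ is birationally a fibre product of finite covers of $X$ and $Y$. For example, the incidence variety of points and lines in the plane is not small for any pair of heights. Over a function field this fails, because all constant points have height zero.
\medskip

We use four known facts. Arithmetic intersection numbers are normalized so as not to depend on the number field; those of nef bundles are non-negative.

\begin{itemize}
\item[(H1)] \cite[Th.~1.10]{Zh95} Let $\bar L$ define a height on a variety $Z$ of dimension $d$. Let $e$ be the infimum of the $\varepsilon$ for which $\{h<\varepsilon\}$ is dense. Then
$$\frac{\bar L^{d+1}}{(d+1)L^d}\le e\le\frac{\bar L^{d+1}}{L^d}.$$
\item[(H2)] \cite[Th.~2.2]{Yu}, \cite[Th.~5.2.2]{YZ} If $\bar A,\bar B$ are nef on a projective variety of dimension $s$ and $\bar A^{s+1}>(s+1)\bar A^s\bar B$, then $h_{\bar A}\ge h_{\bar B}$ on a dense open subset.
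\item[(H3)] \cite[Th.~3.1]{Yu} In the situation of (H1), the Galois orbits of a generic sequence with height tending to zero equidistribute on $Z(\mC)$ to the probability measure $c_1(\bar L)^d/L^d$. Measures of this form have continuous potentials, so they give no mass to proper subvarieties.
\item[(H4)] \cite[Th.~4.1.3 and \S4.6]{YZ} Let $Z\to Y$ be a flat morphism of projective varieties of relative dimension $r$, with $Y$ normal of dimension $s$, and let $\bar L$ be nef on $Z$. The Deligne pairing $\bar N$ of $r+1$ copies of $\bar L$ is nef on $Y$. It satisfies $\bar N\bar M^s=\bar L^{r+1}\bar M^s$ for nef $\bar M$ on $Y$, and $h_{\bar N}(y)=\bar L^{r+1}\cdot Z_y$ for integral fibres $Z_y$.
\end{itemize}

\begin{lemma}\label{Compare}
Let $\bar M,\bar N$ be nef on a projective variety of dimension $s$, with $M^s>0$ and $\bar M^s\bar N=0$. There is an $m$ such that, for each $\varepsilon>0$, we have $h_{\bar N}\le mh_{\bar M}+\varepsilon$ on a dense open subset.
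\end{lemma}

\bp Let $\bar A$ be $m\bar M$ with its metric scaled so as to add $\varepsilon$ to the height. Then $\bar A^{s+1}\ge(s+1)\varepsilon m^sM^s$ and $\bar A^s\bar N=s\varepsilon m^{s-1}M^{s-1}N$. Apply (H2) with $mM^s>sM^{s-1}N$. \ep

It is convenient to regard a sequence of points as one point. Fix a non-principal ultrafilter on the positive integers, and let $\Omega$ be the corresponding ultrapower of $k$. A point $a\in X(\Omega)$ is represented by a sequence $(a_i)$ in $X(k)$. If $X$ carries a height, let $h(a)$ be the limit of $h(a_i)$ along the ultrafilter, and call $a$ \emph{small} if $h(a)=0$. The \emph{locus} $\loc(a)$ is the smallest subvariety over $k$ containing $a$. Since $k$ is countable, a subvariety is small if and only if it is the locus of a small point. Tuples of small points are small. If $a$ is small, every finite extension of $k(a)$ in $\Omega$ is generated by a small point, as one sees by normalizing $\loc(a)$ in it.

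The letters $C,D,E,F$ will denote algebraically closed subfields of $\Omega$ of finite transcendence degree over $k$. We write $\dim E$ for this degree, $EF$ for the algebraic closure of the compositum, and $\gen a$ for the algebraic closure of $k(a)$. The notation $E\perp_FD$ means that $E$ and $D$ are algebraically independent over $F$; we omit $F$ if $F=k$. A field $\gen a$ with $a$ small is called \emph{basic}. A $k$-embedding of a basic field $E$ into $\Omega$ is \emph{admissible} if it takes every small point with coordinates in $E$ to a small point.

\begin{lemma}\label{Extend}
{\rm(a)} If $a$ and $\iota(a)$ are small, then the $k$-embedding $\iota:\gen a\to\Omega$ is admissible.

{\rm(b)} Let $F\subset E$ be basic and $D$ arbitrary. Every admissible embedding $\iota$ of $F$ has an admissible extension to $E$ with $\iota E\perp_{\iota F}D$.
\end{lemma}

\bp (a) Let $b$ be small with coordinates in $\gen a$. Let $\bar M,\bar N$ be the pullbacks to $Z=\loc(a,b)$ of the bundles which define the heights of $a$ and $b$, and put $s=\dim Z$. Then $M^s>0$. By (H1) we have $(\bar M+\bar N)^{s+1}=0$, hence $\bar M^s\bar N=0$. Since $(\iota a,\iota b)$ is generic in $Z$, Lemma~\ref{Compare} shows that $\iota b$ is small.

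(b) Write $E=\gen a$ and $F=\gen b$, with $a,b$ small for $\bar L,\bar M$. After a finite extension of $k(b)$, the projection from $Z=\loc(a,b)$ to $Y=\loc(b)$ has geometrically integral generic fibre, say of dimension $r$. Put $s=\dim Y$. Choose a normal projective modification of $Y$ over which the strict transform of $Z$ is flat, and let $\bar N$ be as in (H4). As $Z$ is small, $\bar N\bar M^s=\bar L^{r+1}\bar M^s=0$. So $h_{\bar N}(\iota b)=0$ by Lemma~\ref{Compare}.

Represent $\iota b$ by points $y_i$ whose fibres $Z_{y_i}$ are integral of dimension $r$. Enumerate the forms over the countable field $D\,\iota F$ which do not vanish identically on $Z_{\iota b}$. Represent the $j$-th one by forms $P_{j,i}$ over $k$ which do not vanish identically on $Z_{y_i}$. By (H1) there is an $x_i\in Z_{y_i}$ with
$$h(x_i)\le h_{\bar N}(y_i)+1/i,\qquad P_{j,i}(x_i)\ne0\quad(j\le i).$$
The point $a'=(x_i)$ is small, and generic in $Z_{\iota b}$ over $D\,\iota F$. Extend $\iota$ by $a\mapsto a'$, then to the algebraic closure, and apply (a). \ep

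For a small point $a$, let $\mu_a$ be the measure of (H3) on $\loc(a)$. We call it the \emph{law} of $a$. For a given height, the law and the locus determine each other.

\begin{lemma}\label{Fubini}
Let $a,b$ be small for $\bar L,\bar M$. Let $r$ be the dimension of the general fibre $Z_y$ of $Z=\loc(a,b)$ over $\loc(b)$, and let $\nu_y$ be the probability measure on $Z_y(\mC)$ proportional to $c_1(\bar L)^r$. Then
$$\mu_{(a,b)}=\int\nu_y\otimes\delta_y\;d\mu_b(y).$$
In particular the marginals of $\mu_{(a,b)}$ are $\mu_a$ and $\mu_b$.
\end{lemma}

\bp Put $s=\dim\loc(b)$. A generic sequence in $Z$ whose height tends to zero has this property for $\bar L+t\bar M$, for all integers $t\ge1$. By (H3), the measure $\mu_{(a,b)}$ is therefore proportional to $(c_1(\bar L)+tc_1(\bar M))^{r+s}$ for all $t$. The terms of degree greater than $s$ in $t$ have mass zero, and the term of degree $s$ has positive mass. Letting $t\to\infty$, we find that $\mu_{(a,b)}$ is proportional to $c_1(\bar L)^rc_1(\bar M)^s$.

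For smooth metrics, the required expression for this last measure is Fubini's theorem. Our metrics are uniform limits of smooth semipositive ones. Test against a continuous function supported over the flat locus. First pass to the limit on $M$, using the continuity of fibre integrals. Then pass to the limit on $L$, using dominated convergence. \ep

\noindent{\bf Proof of Theorem \ref{Mod} }\, Let $(a,b)$ be a small generic point of $Z$. Replacing $X,Y$ by their normalizations in $K_X,K_Y$, we may assume that $k(a)=K_X$ and $k(b)=K_Y$. The general fibres $Z_y\subset X$ and $Z^x\subset Y$ are then irreducible. By Lemma~\ref{Extend} there is a sequence of small points
$$a_0=a,\quad b_0=b,\quad a_1,\quad b_1,\quad a_2,\ \dots$$
in which $a_{j+1}$ is generic in $Z_{b_j}$, and $b_{j+1}$ is generic in $Z^{a_{j+1}}$, over all the preceding points. By Lemma~\ref{Fubini} and induction, the law of any initial segment is that of a Markov chain. Its transition measures are the measures $\nu_y$ on $Z_y$ and their analogues $\nu^x$ on $Z^x$.

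Define $Q:L^2(\mu_a)\to L^2(\mu_b)$ by $Q\varphi(y)=\int\varphi\,d\nu_y$. By Lemma~\ref{Fubini} this is a conditional expectation for $\mu_{(a,b)}$, and its adjoint is $Q^*\psi(x)=\int\psi\,d\nu^x$. Put $P=Q^*Q$. For real continuous functions, the Markov property gives
\begin{equation}\label{Markov}
\int\varphi\otimes\varphi'\,d\mu_{(a_0,a_j)}=(\varphi,P^j\varphi'),\qquad
\int\varphi\otimes\psi\,d\mu_{(a_0,b_j)}=(\varphi,P^jQ^*\psi).
\end{equation}

As $a_j$ lies in $Z_{b_j}$, the point $(a_0,a_j)$ is a specialization of $(a_0,a_{j+1})$. So the irreducible varieties $\loc(a_0,a_j)\subset X\times X$ increase with $j$, and two consecutive ones are equal. The corresponding laws are then equal, and (\ref{Markov}) gives $P^j=P^{j+1}$. Since $P$ is self-adjoint, it follows that $P^2=P$. Hence
$$\|Q(1-P)\varphi\|^2=\bigl(P(1-P)\varphi,(1-P)\varphi\bigr)=0,$$
that is, $PQ^*=Q^*$. By (\ref{Markov}) again, $(a_0,b_1)$ has the same law as $(a_0,b_0)$. Therefore $a_0\in Z_{b_1}$.

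By construction $\gen{a_0}\perp_{\gen{b_0}}\gen{a_1,b_1}$, so $a_0$ is generic in $Z_{b_0}$ over $\gen{b_0,b_1}$. Thus $Z_{b_0}\subset Z_{b_1}$, and these irreducible varieties of the same dimension coincide. Their field of definition $K_0$ over $k$ lies in $k(b_0)\cap k(b_1)$. Since $b_0$ and $b_1$ are independent over $a_1$, it is algebraic over $k(a_1)$. But $(a_1,b_0)$ and $(a,b)$ have the same locus, so $K_0$ is also algebraic over $k(a)$. We conclude that $K_0\subset K_X\cap K_Y$. The locus $Z_b$ of $a$ over $K_Y$ is thus defined over $K_X\cap K_Y$, which is the assertion. \ep

In particular, two basic fields are independent over their intersection. We need the same for these intersections themselves. Call a field \emph{small} if it is the intersection of two basic fields.

\begin{prop}\label{Lattice}
{\rm(a)} Let $F\subset E$, with $F$ small and $E$ basic, and let $D$ be arbitrary. There is an admissible embedding $\iota$ of $E$ which is the identity on $F$ and satisfies $\iota E\perp_FD$.

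{\rm(b)} Admissible embeddings take small subfields to small fields.

{\rm(c)} If $F_1,F_2$ are small, so are $F_1F_2$ and $F_1\cap F_2$. Moreover $F_1\perp_{F_1\cap F_2}F_2$, that is,
$$\dim F_1F_2+\dim(F_1\cap F_2)=\dim F_1+\dim F_2.$$
\end{prop}

\bp We first show that $F$ is small if and only if it has the following property:
\begin{itemize}
\item[$(*)$] for every $D$ there is a basic field $E'\supset F$ with $E'\perp_FD$.
\end{itemize}
Let $F=E_1\cap E_2$ with $E_1,E_2$ basic. Extend the identity of $E_1$ to an admissible embedding $\iota$ of $E_1E_2$ with $\iota E_2\perp_{E_1}D$. Theorem~\ref{Mod} gives $\iota E_2\perp_FE_1$, so $E'=\iota E_2$ will do. Conversely, $(*)$ provides two basic fields which contain $F$ and are independent over it. Their intersection is $F$.

(a) Choose a basic $E'\supset F$ with $E'\perp_FE$. Extend its identity to an admissible embedding $\iota$ of $EE'$ with $\iota E\perp_{E'}D$. Since $\iota E\perp_FE'$, we get $\iota E\perp_FD$.

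(b) With the same $E'$ we have $F=E\cap E'$, and any admissible embedding of $E$ extends to $EE'$.

(c) Given $D$, choose basic fields $E_i\supset F_i$, first with $E_1\perp_{F_1}F_2D$ and then with $E_2\perp_{F_2}E_1D$. Then $E_1E_2\perp_{F_1F_2}D$, so $F_1F_2$ satisfies $(*)$. Also $E_1\cap E_2=F_1\cap F_2$. This field is therefore small, and $E_1,E_2$ are independent over it. \ep

A \emph{copy} of a point is its image under an admissible embedding. By Lemma~\ref{Extend} this defines an equivalence relation on the points with coordinates in basic fields, and such a point has copies independent of any given field.

\begin{lemma}\label{Stat}
Suppose that $\gen u$ and $\gen v$ are small and independent. Let $u',v'$ be copies of $u,v$ which are independent of each other. Then $(u',v')$ is a copy of $(u,v)$.
\end{lemma}

\bp Replacing $(u',v')$ by a copy, we may assume that $u'=u$. Choose a basic $E\supset\gen u$ with $E\perp_{\gen u}\gen{v,v'}$, and a basic $F\supset\gen v$ with $F\perp_{\gen v}E$. Let $\iota$ be an admissible embedding of $F$ with $\iota v=v'$. By Proposition~\ref{Lattice} we can arrange that $\iota F\perp_{\gen{v'}}E$. Then $E$ is independent of $F$ and of $\iota F$, hence linearly disjoint from each over $k$. So $\iota$ extends to an embedding of $EF$ which fixes $E$. It is admissible by Lemma~\ref{Extend}(a). \ep

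\section{The group attached to a relation}

\begin{theor}\label{Group}
Let $X_1,\dots,X_n$ be projective varieties with heights, with $n\ge3$. Let $Z\subset\prod X_i$ be a small subvariety of codimension $\delta$ which maps onto every product of $n-1$ of the factors. Then there are a semi-abelian variety $G$ of dimension $\delta$, finite covers $X_i'\to X_i$ and dominant rational maps $\psi_i:X_i'\dashrightarrow G$, such that $Z$ is the closure of the image of an irreducible component of
$$\{\psi_1(x_1)+\dots+\psi_n(x_n)=0\}.$$
\end{theor}

Let $G$ be a connected algebraic group over $k$. We call a generic point $g\in G(\Omega)$ a \emph{group point} if $\gen g$ is small, and if $\gen{g^{-1}g'}$ is small for a copy $g'$ of $g$ independent of $g$. By Lemma~\ref{Stat} the choice of $g'$ does not matter, and copies of group points are group points. We shall prove the following statement.

\begin{theor}\label{Group2}
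Let $E_1,\dots,E_n$ be small fields, with $n\ge3$, any $n-1$ of which are independent. Put $\delta=\sum\dim E_i-\dim E_1\cdots E_n$. Then there are a semi-abelian variety $G$ of dimension $\delta$ and group points $g_i\in G(E_i)$ with $g_1+\dots+g_n=0$.
\end{theor}

This implies Theorem~\ref{Group}. Indeed, take $E_i=\gen{a_i}$ for a small generic point $(a_i)$ of $Z$, and let $X_i'$ be the normalization of $X_i$ in $k(a_i,g_i)$. Where the resulting maps $\psi_i$ are smooth, the equation $\sum\psi_i=0$ defines a set of pure codimension $\delta$. It contains a lift of $(a_i)$, whose locus also has codimension $\delta$.
\medskip

We begin with two properties of a group point $g$. Call the copies of $g^{-1}g'$ the \emph{differences} of $g$. If $w$ is a difference independent of $g$, then $(g,w)$ is a copy of $(g,g^{-1}g')$ by Lemma~\ref{Stat}. Hence $gw$ is a copy of $g$. Likewise, a pair of independent differences is a copy of $(g^{-1}g',g'^{-1}g'')$, where $g,g',g''$ are independent copies. So its product is a difference. Exchanging $g$ and $g'$ shows that the inverse of a difference is a difference.

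\begin{lemma}\label{Semiab}
A group $G$ which has a group point is a semi-abelian variety.
\end{lemma}

\bp Put $d=\dim G$. Let $w_1,x,w_2$ be independent differences, so that $y=w_1xw_2$ is a difference too. By Proposition~\ref{Lattice}, the fields $\gen{x,y}$ and $\gen{w_1,w_2}$ are independent over their intersection $C$, and $\dim C=2d+2d-3d=d$. The locus of $(x,y)$ over $\gen{w_1,w_2}$ is the graph of $t\mapsto w_1tw_2$. This map is therefore defined over $C$. Taking $t=1$ gives $C=\gen{w_1w_2}$. For every $t\in G(k)$, the point
$$w_1tw_1^{-1}=(w_1tw_2)(w_1w_2)^{-1}$$
thus has coordinates in $\gen{w_1}\cap\gen{w_1w_2}=k$. As $w_1$ is generic, $t$ is central. So $G$ is commutative, and we write it additively.

If $w,w'$ are independent differences, so are $w+w'$ and $w-w'$. Hence $2w$ is a copy of $w$. Suppose now that $G$ is not semi-abelian. It then has a quotient $G'$ which is an extension of an abelian variety $A$ by ${\mathbb G}_a$. Let $v\in G'(\Omega)$ and $\bar v\in A(\Omega)$ be the images of $w$. Write $v=\psi(a)$, with $a$ small and $\psi$ a rational map on $\loc(a)$. Every copy of $v$ has the form $\psi(a')$ for a small generic point $a'$ of $\loc(a)$.

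On a dense open subset of $\loc(a)$, the N\'eron-Tate height $\hat h$ of the image in $A$ is at most a constant times $h+1$. So $\hat h$ is bounded on the copies of $\bar v$. These include all $2^j\bar v$; hence $\bar v$ is a small point for $\hat h$.

Next write $2v=\psi(a')$. The identity $\psi(x')=2\psi(x)$ holds $\mu_{(a,a')}$-almost everywhere, and both marginals are $\mu_a$. So $\psi_*\mu_a$ is invariant under multiplication by $2$. As a real Lie group, $G'(\mC)$ is the product of ${\mathbb G}_a(\mC)$ and a compact subgroup $U$ which maps bijectively onto $A(\mC)$. A probability measure on $\mC$ invariant under doubling is concentrated at $0$. Hence $\mu_a$ is carried by $\psi^{-1}(U)$.

Now apply Lemma~\ref{Fubini} to $(a,\bar v)$. Since $v$ is transcendental over $\gen{\bar v}$, the map $\psi$ is non-constant on each component of a general fibre $Z_y$. But $\psi^{-1}(U)$ meets $Z_y$ in a single fibre of $\psi$, which has measure zero for $\nu_y$. So $\mu_a(\psi^{-1}(U))=0$, a contradiction. \ep

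\begin{lemma}\label{Coset}
Let $g_i$ be group points of $G_i$ for $1\le i\le m$. The locus $V$ of $g=(g_1,\dots,g_m)$ is a translate of a connected algebraic subgroup $H$ of $G=\prod G_i$. For $t\in V(k)$, the point $g-t$ is a group point of $H$.
\end{lemma}

\bp The argument is that of \cite{HP}. Choose differences $w_i$ of the $g_i$ such that $w=(w_i)$ is generic in $G$ over $\gen g$. Each $g_i+w_i$ is a copy of $g_i$. So $\gen{g+w}$ and $\gen w$ are small, and independent over their intersection $C$. The locus $V+w$ of $g+w$ over $\gen w$ is thus defined over $C$. Let $H$ be the stabilizer of $V$. Then the image of $w$ in $G/H$ has coordinates in $C$. The image of $g$ therefore has coordinates in $\gen{g+w}\cap\gen g=k$, and $V$ is a coset of $H$. The last assertion holds because a compositum of small fields is small. \ep

In particular, if $g'\in G'(\Omega)$ and $g''\in G''(\Omega)$ are group points with $\gen{g'}=\gen{g''}$, then $H$ is isogenous to both factors. Hence
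\begin{equation}\label{Isog}
\beta(g')=mg''+t
\end{equation}
for an isogeny $\beta:G'\to G''$, an integer $m\ge1$ and some $t\in G''(k)$. Note also that isogenies, and translations by $k$-points, preserve group points.
\medskip

\noindent{\bf Proof of Theorem \ref{Group2} }\, By Proposition~\ref{Lattice}, the small field $E_1\cap E_2\cdots E_n$ has dimension $\delta$. If we put it in place of $E_1$, the hypothesis and the number $\delta$ are unchanged. Doing this for each index in turn, we may assume that all $E_i$ have dimension $\delta$. We call such a family an \emph{$n$-gon}, and argue by induction on $n$.

For $n=3$ we use Hrushovski's group configuration theorem in the following form (see \cite[Ch.~5, Th.~4.5]{Pi} or \cite{BB}). Suppose that six fields of dimension $\delta$ generate a field of dimension $3\delta$, and that each of
$$(E_1,E_2,E_3),\quad(E_1',E_2',E_3),\quad(E_1,E_1',C),\quad(E_2,E_2',C)$$
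consists of pairwise independent fields generating a field of dimension $2\delta$. Then there is a connected algebraic group $G$ over $k$, with independent generic points $u,v$, such that $E_1=\gen u$, $E_2=\gen v$ and $E_3=\gen{uv}$. (Every other triple generates all six fields, and so is independent, as the usual statement requires. No extra parameters are needed, since they can be specialized into $k$.)

To obtain such a configuration, use Proposition~\ref{Lattice}(a) to find an admissible embedding $\iota$ fixing $E_3$ with $\iota(E_1E_2)\perp_{E_3}E_1E_2$. Put $E_i'=\iota E_i$. Any three of $E_1,E_2,E_1',E_2'$ generate the same field of dimension $3\delta$, and so are independent. Put $C=E_1E_1'\cap E_2E_2'$. Then $\dim C=\delta$ by Proposition~\ref{Lattice}(c), and $C$ is independent of each of the four fields. So the theorem applies.

Let $v'$ be a copy of $v$ independent of $(u,v)$. Then $(u,v')$ is a copy of $(u,v)$, so $\gen{uv'}$ is small. The field $\gen{v,v'}\cap\gen{uv,uv'}$ is small of dimension $\delta$ and contains the coordinates of $v^{-1}v'$. Hence it equals $\gen{v^{-1}v'}$, and $v$ is a group point. By Lemma~\ref{Semiab}, $G$ is semi-abelian. By symmetry $u$ and $-u-v$ are group points as well. This settles the case $n=3$.

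For $n\ge4$, the small field $F=E_1E_2\cap E_3\cdots E_n$ has dimension $\delta$. It is independent of $E_1$ and of $E_2$, and of any $n-3$ of the remaining fields. So $(E_1,E_2,F)$ is a $3$-gon and $(F,E_3,\dots,E_n)$ is an $(n-1)$-gon. By induction we obtain relations
$$g_1'+g_2'=g'\quad\hbox{in }G',\qquad g''+g_3''+\dots+g_n''=0\quad\hbox{in }G'',$$
between group points, with $\gen{g'}=\gen{g''}=F$. In the notation of (\ref{Isog}), take $G=G''$, $g_1=\beta(g_1')-t$, $g_2=\beta(g_2')$, and $g_i=mg_i''$ for $i\ge3$. \ep

\noindent{\bf Remark} Let $V$ be a small subvariety of an abelian variety. The proof of Lemma~\ref{Coset} applies to a small generic point $g$ of $V$ and an independent small generic point $w$ of the abelian variety. It shows that $V$ is a coset. So Theorem~\ref{Mod} contains the theorems of Raynaud and of Ullmo and Zhang over $\Qb$.

\section{Proof of the dynamical statements}

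Let $(X,f)$ be a polarized dynamical system, with its canonical height. Let $a$ be a small generic point of $X$, and put $K=k(a)$ and $E=\gen a$. On a group isogenous to the product of a torus and an abelian variety, we write $\hat h$ for the sum of the Weil height and the N\'eron-Tate height.

\begin{prop}\label{Affine}
There are an affine quotient $\pi:X\dashrightarrow G/\Gamma$ and a group point $g\in G(E)$ above $\pi(a)$, such that every group point with coordinates in $E$ has coordinates in $\gen g$. Moreover $G$ is isogenous to the product of a torus and an abelian variety, and $\hat h(g)=0$.
\end{prop}

\bp Choose a $k$-automorphism $\sigma$ of $E$ with $\sigma(a)=f(a)$. By Lemma~\ref{Extend}(a), both $\sigma$ and the elements of $\Gal(E|K)$ are admissible. Choose a group point $g$ with coordinates in $E$ for which $\dim\gen g$ is maximal. By Lemma~\ref{Coset}, every other one has coordinates in $\gen g$. The same lemma allows us to replace $g$ by a translate of the tuple of its conjugates over $K$. So we may assume that $k(g)$ is stable under $\Gal(E|K)$.

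Consider the field $R=k(g,\sigma g,\sigma^2g,\dots)$. By (\ref{Isog}), it lies in the extension of $K(g)$ generated by all division points of $g$. The Galois group of that extension is a closed subgroup of some $\widehat{\mathbb Z}^r$, so it has only finitely many open subgroups of each index. Since $\sigma^jK\subset K$, each $\sigma^jg$ has degree at most $[K(g):K]$ over $K$. Therefore $R$ lies in a finite extension of $K$, and is finitely generated. It is stable under $\Gal(E|K)$, because $\sigma^{-j}\tau\sigma^j$ fixes $K$ whenever $\tau$ does. By Lemma~\ref{Coset} we may now replace $g$ by a group point which generates $R$. Let $G$ be its group.

The locus of $(g,\sigma g)$ is a coset which projects birationally onto the first factor. So $\sigma g=\alpha(g)$, where $\alpha$ is an isogeny followed by a translation. In the same way, $\Gal(E|K)$ acts on $R$ through a finite group $\Gamma$ of automorphisms of the variety $G$. The field $R^\Gamma=R\cap K$ is mapped into itself by $\sigma$. Hence $\alpha$ induces a map $\bar\alpha$ on $G/\Gamma$, and the inclusion $R^\Gamma\subset K$ defines a map $\pi$ with $\pi\circ f=\bar\alpha\circ\pi$.

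Let $T$ be the maximal torus of $G$ and $A=G/T$. Let $t_i$ and $a_j$ be the eigenvalues of the linear part of $\alpha$ on $\Lie T$ and $\Lie A$. The dynamical degrees of $f$ are $\lambda_p(f)=q^p$. The formula of Dinh and Nguy\^en \cite{DN} expresses them through the relative degrees:
$$\lambda_p(f)=\max_j\lambda_j(\bar\alpha)\,\lambda_{p-j}(f|\pi).$$
It also shows that $\lambda_j(\bar\alpha)=\lambda_j(\alpha)$. We obtain $\lambda_1(\alpha)\le q$ and $\lambda_p(f|\pi)\le q^p$. Taking $p=\dim X$ in the formula then gives $\deg\alpha\ge q^{\dim G}$. On the other hand (see \cite{MSa}),
$$\lambda_1(\alpha)=\max(|t_i|,|a_j|^2),\qquad\deg\alpha=\prod|t_i|\prod|a_j|^2.$$
Hence $|t_i|=q$ and $|a_j|=\sqrt q$ for all $i,j$.

In particular $1$ is not an eigenvalue, so $\alpha$ has a fixed point. We take it as the origin; then $\alpha$ is an isogeny and $\pi$ is an affine quotient. Let $\chi$ be the characteristic polynomial of $\alpha$ on $H_1(A,{\mathbb Z})$. Then $\chi(\alpha)$ maps $G$ into $T$ and is an isogeny on $T$. This gives an $\alpha$-equivariant isogeny $G\to T\times A$.

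Finally, the points $\alpha^jg=\sigma^jg$ are copies of $g$. As in Lemma~\ref{Semiab}, their heights $\hat h$ are bounded. Since $\alpha^{-j}$ tends to zero in $\End(T\times A)\otimes{\mathbb R}$, we have $\hat h\le\varepsilon_j\,\hat h\circ\alpha^j$ with $\varepsilon_j\to0$. So $\hat h(g)=0$. \ep

\noindent{\bf Proof of Theorem \ref{DMM} }\, Preperiodic points have canonical height zero, so (a) implies (b).

Assume (b). Let $(a_i)$ be a small generic point of $Z$, and let $\delta$ be the codimension of $Z$. Let $\pi_i$ and $g_i$ be attached to $a_i$ by Proposition~\ref{Affine}. The locus $V$ of $(g_i)$ is a coset of a connected subgroup $H$ by Lemma~\ref{Coset}. Its image in $(\prod G_i)/H$ is a $k$-point of height zero, hence a torsion point. So $V$ is a torsion coset.

By Theorem~\ref{Group2} and the maximality of the $g_i$, the fields $\gen{g_i}$ contain subfields of dimension $\delta$ whose compositum has dimension $(n-1)\delta$. Thus $V$ has codimension at least $\delta$. Choose smooth dense open subsets $U_i\subset X_i$ on which $\pi_i$ is defined and flat, and put $U=\prod U_i$ and $\pi=\prod\pi_i$. Then $U\cap\pi^{-1}(\bar V)$ has codimension at least $\delta$ and contains the generic point of $Z$. This proves (c).

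To prove that (c) implies (a), first consider a single affine quotient. Let $\tilde X$ be the normalization of the closure of its graph in $X\times G/\Gamma$, with projection $p$ to $G/\Gamma$. The map $f\times\bar\alpha$ induces a finite surjective endomorphism $\tilde f$ of $\tilde X$. An irreducible component of $p^{-1}(v)$ is also a component of $\tilde f^{-1}(p^{-1}(\bar\alpha v))$, which is a finite union of fibres of $p$. By the going-down theorem, $\tilde f$ maps it onto a component of $p^{-1}(\bar\alpha v)$. If $v$ is the image of a torsion point, its orbit is finite. The components of $p^{-1}(v)$ then map to preperiodic subvarieties of $X$. These have dense sets of preperiodic points, since periodic points are dense in any polarized dynamical system \cite[Th.~5.1]{Fa}.

Now assume (c), and define $U$ and $\pi$ as above. Since $Z$ maps onto each factor, it meets $U$. Some dense open subset $Z^\circ$ of $Z$ is open in $U\cap\pi^{-1}(\bar V)$. The map $Z^\circ\to\bar V$ is flat, hence open, so its fibres over the images of torsion points are dense in $Z$. Each of them is open in a product of fibres of the $\pi_i$. By the preceding paragraph it has a dense set of preperiodic points. This proves (a). \ep

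\noindent{\bf Proof of Corollary \ref{Binary} }\, Let $(a_i)$ be a small generic point of $Z$ and put $E_i=\gen{a_i}$. By Proposition~\ref{Affine}, no $E_i$ contains the coordinates of a group point of positive dimension. Consider any finite family of pairwise independent small fields, each contained in some $E_i$. It must be independent, for otherwise Theorem~\ref{Group2} would apply to a minimal dependent subfamily. This proves (i).

For (ii), consider the minimal small subfields of $E_i$ other than $k$. By Proposition~\ref{Lattice} they are pairwise independent. So they are independent, and finite in number. They are permuted by the automorphism $\sigma$ used above, and each is preserved by a power of $\sigma$. Primitivity shows that $E_i$ itself is minimal. Hence any two of the $E_i$ are equal or independent, and the distinct ones are independent. Grouping the indices according to equality of the $E_i$ gives the required partition. \ep

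\end{document}
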